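\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{lemma}{\bf Lemma}

\begin{document}

\title{On the energy barriers of the mixed even $p$-spin model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how much energy must be given up to travel between two configurations of the mixed even $p$-spin model by polynomially many single spin flips. We prove that between two peaks this barrier has a nonrandom thermodynamic limit, that the limit is the same for all pairs of peaks with a given overlap, and that it is given by a variational formula of Parisi type. The result applies in particular to the equidistant configurations that Chen, Handschy and Lerman constructed at every energy level. Our second main result concerns all pairs of configurations simultaneously: a path of polynomial length can always be replaced by one of linear length, at an arbitrarily small cost in energy per spin. As a consequence, we also obtain the level at which superlevel sets percolate along such paths. The main tool is a regularity theorem, which says that near any configuration chosen with full knowledge of the disorder, the Hamiltonian is a planted model up to a small uniform error.
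\end{abstract}

\tableofcontents

\section{Introduction}

At low temperature a spin glass stays for long periods near a peak of its Hamiltonian and moves to another peak by a rare activated transition. A description of the landscape therefore has two parts: where the peaks are, and how far one has to descend in order to pass between them.

For mean field models much is known about the first part. Critical points of spherical models were counted by Auffinger--Ben Arous--\v Cern\'y \cite{ABC} and Subag \cite{S17}. For Ising spins, the existence of many nearly orthogonal peaks was proved by Chatterjee \cite{Ch} and Ding--Eldan--Zhai \cite{DEZ}. Chen--Handschy--Lerman \cite{CHL} showed that there are exponentially many, and found such equidistant families at every energy level.

The second part has a long history in physics; see Kurchan--Parisi--Virasoro \cite{KPV}, Lopatin--Ioffe \cite{LI}, Ros--Biroli--Cammarota \cite{RBC} and Rizzo \cite{Ri}. Chains of coupled replicas were used by Franz--Parisi \cite{FP} to model slow dynamics and by Barbier \cite{Ba} to study connected solutions of constraint satisfaction problems. The rigorous results are bounds. Barriers of order $N$ were established in various regimes by Ben Arous--Jagannath \cite{BJ}, Gheissari--Jagannath \cite{GJ}, Chen--Gamarnik--Panchenko--Rahman \cite{CGPR}, Sellke \cite{Se} and Kouraich--Warzel \cite{KW}. For equilibrium states of the Sherrington--Kirkpatrick model, bounds of sublinear order appear in \cite{OA}. To our knowledge, no barrier of order $N$ between the peaks of a $p$-spin model has been shown to converge after division by $N$. The usual interpolation methods do not apply directly, because a barrier is a maximum over paths of a minimum, and a path involves an unbounded number of replicas.

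In this paper we prove convergence, and identify the limit, for paths whose length is at most an arbitrary power of $N$. We do not treat exponentially long paths; see Subsection \ref{sub:open}.

\subsection{The mixed even $p$-spin model}

Let $\Sigma_N=\{-1,+1\}^N$. For even $p\geq2$, let $G^{(p)}\in(\R^N)^{\otimes p}$ be independent tensors with i.i.d.\ standard Gaussian entries, and put
\[
H_N(x)=\sum_{p}c_pN^{-(p-1)/2}\la G^{(p)},x^{\otimes p}\ra,\qquad \xi(s)=\sum_pc_p^2s^p,
\]
where $0<\sum_p2^pc_p^2<\infty$. Thus $\e H_N(\sigma)H_N(\tau)=N\xi(R(\sigma,\tau))$ with $R(\sigma,\tau)=\la\sigma,\tau\ra/N$. We write $d(\sigma,\tau)=(1-R(\sigma,\tau))/2$ for the normalized Hamming distance. For $h\in\R$, set
\[
m_N(\sigma)=\frac1N\sum_{i=1}^N\sigma_i,\qquad H_N^h(\sigma)=H_N(\sigma)+hNm_N(\sigma),\qquad M(h)=\lim_{N\to\infty}\max_{\sigma\in\Sigma_N}\frac{H_N^h(\sigma)}N.
\]
The limit exists almost surely, is nonrandom, and is differentiable in $h$ \cite[Section 4.1]{CHL}. ``With high probability'' means with probability tending to one as $N\to\infty$.

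\subsection{Energy barriers}

Fix $h$. A path of length $\ell$ is a sequence $\sigma^0,\ldots,\sigma^\ell$ in $\Sigma_N$ in which consecutive terms differ in at most one spin. For $L\geq N$, the \emph{pass level} between $\sigma$ and $\tau$ is
\[
\Gamma_N^L(\sigma,\tau)=\max\Bigl\{\min_{0\leq t\leq \ell}\frac{H_N^h(\sigma^t)}N:\ \sigma^0,\ldots,\sigma^\ell\mbox{ is a path from $\sigma$ to $\tau$},\ \ell\leq L\Bigr\}.
\]
The barrier per spin from $\sigma$ to $\tau$ is $H_N^h(\sigma)/N-\Gamma_N^L(\sigma,\tau)$.

Fix two more fields $h_1,h_2$. For $q\in[-1,1]$ and $\eta>0$, let $S_N(q,\eta)$ be the set of pairs $(\sigma,\tau)$ with
\[
|R(\sigma,\tau)-q|\leq\eta,\qquad \frac{H_N^{h_1}(\sigma)}N\geq M(h_1)-\eta,\qquad \frac{H_N^{h_2}(\tau)}N\geq M(h_2)-\eta.
\]
Call $q$ \emph{admissible} if for each $\eta>0$ this set is nonempty with high probability. The basic case is $h_1=h_2=h$, where the endpoints are peaks of $H_N^h$. When all three fields vanish, $q=-1$ is admissible by symmetry and $q=0$ is admissible by \cite[Theorem 1]{CHL}. More generally, for $h_1=h_2\geq0$ that theorem provides an admissible overlap $q_{h_1}$ and exponentially many configurations, any two of which form a pair in $S_N(q_{h_1},\eta)$. Their energies $H_N/N$ range over $(0,M(0)]$ as $h_1$ varies, and the choice $h=0$ gives the barriers of $H_N$ between them.

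The limit is expressed through the Parisi functional of $n+1$ coupled replicas, indexed by $0,\ldots,n$. Let $\mathcal D_n$ be the convex hull of the matrices $xx^T$, $x\in\{-1,+1\}^{n+1}$. Take $Q\in\mathcal D_n$, $a\in[0,\infty)^{n+1}$ and $b\in\R^{n+1}$. Consider a symmetric matrix $B$, numbers $0<\zeta_0<\cdots<\zeta_{r-1}<1$, and matrices $0=Q^0\leq\cdots\leq Q^r=Q$ in the positive semidefinite order. Let $z^1,\ldots,z^r$ be independent centered Gaussian vectors with covariances $\xi'(Q^j)-\xi'(Q^{j-1})$, where functions act entrywise. Define
\[
\Phi_r=\log\sum_{x\in\{-1,+1\}^{n+1}}\exp\Bigl(\sum_{t=0}^nx_t\Bigl(b_t+a_t\sum_{j=1}^rz^j_t\Bigr)+\la x,Bx\ra\Bigr),\qquad \Phi_j=\frac1{\zeta_j}\log\e_{z^{j+1}}e^{\zeta_j\Phi_{j+1}}.
\]
With $\theta(s)=s\xi'(s)-\xi(s)$, set
\begin{align*}
\mathcal P(Q,a,b)&=\inf\Bigl\{\Phi_0-\tr(BQ)-\frac12\sum_{j=0}^{r-1}\zeta_j\bigl\la a,(\theta(Q^{j+1})-\theta(Q^j))a\bigr\ra\Bigr\},\\
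\mathcal G(Q,a,b)&=\lim_{\beta\to\infty}\beta^{-1}\mathcal P(Q,\beta a,\beta b),
\end{align*}
the infimum being over $B,r,(\zeta_j),(Q^j)$. The limit exists by Subsection \ref{sub:vector}.

The overlap matrices of discretized paths form the sets
\[
\mathcal D_n(\delta,q)=\bigl\{Q\in\mathcal D_n:\ Q_{t-1,t}\geq1-\delta\mbox{ for }1\leq t\leq n,\ \ |Q_{0,n}-q|\leq\delta\bigr\}.
\]
Let $e_0,\ldots,e_n$ be the standard basis. For $0<\delta<1$ and $\lambda\geq0$, define
\begin{align*}
V_q(\delta,\lambda)=\sup_{n\geq1}\ \sup_{Q\in\mathcal D_n(\delta,q)}\ \inf_w\ &\mathcal G\bigl(Q,\ w+\lambda(e_0+e_n),\ hw+\lambda(h_1e_0+h_2e_n)\bigr)\\
&-\lambda\bigl(M(h_1)+M(h_2)\bigr),
\end{align*}
where $w$ runs over the probability vectors on $\{0,\ldots,n\}$. Here $Q$ is the shape of the path, $w$ locates its bottleneck, and $\lambda$ forces its ends to be peaks. Finally, let
\[
\Gamma(q)=\inf_{0<\delta<1}V_q(\delta,1/\delta).
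\]

\begin{theorem}\label{thm1}
Let $q$ be admissible. Then $\Gamma(q)$ is finite. For every $\varepsilon>0$ there exist $\eta>0$ and $K\geq1$ such that, for every $A>1$, with high probability
\[
\bigl|\Gamma_N^L(\sigma,\tau)-\Gamma(q)\bigr|\leq\varepsilon\qquad\mbox{for all $(\sigma,\tau)\in S_N(q,\eta)$ and all $KN\leq L\leq N^A$.}
\]
\end{theorem}

Thus every pair of peaks with overlap $q$ is separated by the same barrier $M(h)-\Gamma(q)$. For example, in zero field the barrier between the ground state and its global flip, over paths of length $N^A$, converges to $M(0)-\Gamma(-1)$. For the pure model with even $p\geq4$ this constant is strictly positive, by the overlap gap proved in \cite{CGPR}.

\subsection{Short paths}

The limit in Theorem \ref{thm1} does not depend on $A$. This reflects a property of the entire landscape, which is our second main result.

\begin{theorem}\label{thm2}
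For every $\varepsilon>0$ there exists $K\geq1$, depending only on $\varepsilon,\xi,h$, with the following property. For every $A>1$ there is $C>0$ such that, with probability at least $1-Ce^{-N/C}$,
\[
\Gamma_N^{KN}(\sigma,\tau)\geq\Gamma_N^{N^A}(\sigma,\tau)-\varepsilon\qquad\mbox{for all }\sigma,\tau\in\Sigma_N.
\]
\end{theorem}

In words, if two configurations can be joined above some level by polynomially many flips, then they can be joined above a slightly lower level by a bounded number of flips per spin. No pair is excluded: the statement covers metastable states and any other exponentially rare configurations.

Leaving the endpoints free, we obtain the highest level at which a superlevel set contains a path of polynomial length that spans a prescribed distance.

\begin{theorem}\label{thm3}
Let $A>1$, and let $q_N\to q\in[-1,1]$ be values taken by the overlap on $\Sigma_N$. Then, in probability,
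\[
\lim_{N\to\infty}\ \max_{R(\sigma,\tau)=q_N}\Gamma_N^{N^A}(\sigma,\tau)=\inf_{0<\delta<1}V_q(\delta,0).
\]
\end{theorem}

\subsection{Main ideas of proofs}

For a fixed number of replicas with prescribed overlaps, Panchenko's formula \cite{P18} gives the maximum of any weighted sum of their energies. The formula is differentiable in the weights, for the same reason as in \cite{P08}. We deduce that the maximum of the \emph{smallest} energy is obtained by minimizing over the weights. This accounts for the form of $V_q$. The main difficulty is to reduce to a fixed number of replicas, that is, to prove Theorem \ref{thm2}.

We shorten a long path one segment at a time. The ends of a segment depend on the disorder in an uncontrolled way, and the landscape around them may be exponentially atypical. Theorem \ref{thm4} below describes it nevertheless. After a partition of the sites into boundedly many blocks, $H_N$ is uniformly close to a function of the block magnetizations plus a Gaussian field with an explicit covariance. To prove this, we write the disorder as a sum of $J$ independent pieces and treat them in reverse order. In each piece we reveal the part that is at most linear in the fluctuations within blocks, and we replace the rest by a fresh Gaussian tensor using Talagrand's transport inequality \cite{T96}. Each replacement causes an error of order $N/\sqrt J$, and there are $J$ of them. However, the errors are quadratic in nearly orthogonal sets of directions, so their sum is still of order $N/\sqrt J$.

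The refinement of partitions follows the pattern of regularity lemmas such as \cite{FK}. Splitting Gaussian disorder into many pieces is familiar from \cite{BM}, and comparing tilted Gaussian measures with simpler ones by transport is familiar from \cite{El}. The field that remains is a mixture of the band Hamiltonians of \cite{S24,CPS}.

In the planted model the endpoints are deterministic. A sequence of $N^{1/3}$ configurations has only $e^{o(N)}$ possible overlap matrices, so one of them may be fixed. We then regard a whole system of size $\nu$, carrying such a sequence, as a single vector spin. The comparison of Guerra--Toninelli \cite{GT}, together with the minimax principle above, shows that much larger systems contain equally good sequences with the \emph{same} number of terms. This shortens paths by a power of $N$, and boundedly many repetitions give Theorem \ref{thm2}.

Lastly, the event that a given pair is nearly maximal is convex in the disorder. Gaussian concentration survives conditioning on it, and this shows that all pairs of peaks behave alike.

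\subsection{Open questions}\label{sub:open}

We have not been able to remove the bound $L\leq N^A$. Each round of shortening costs $o(1)$ in energy per spin, and a path of exponential length would need too many rounds. For unrestricted paths, Theorem \ref{thm1} therefore gives only an upper bound on the barrier. We conjecture that Theorem \ref{thm2} holds with $2^N$ in place of $N^A$. Theorems \ref{thm1} and \ref{thm3} would then extend with no change in their proofs.

It would also be interesting to evaluate $\Gamma(q)$ in the pure models, and to find an analogous formula for free energy barriers at positive temperature.

\subsection{Organization of the paper}

Section \ref{sec2} recalls two forms of the Parisi formula and derives the minimax principle. Section \ref{sec3} proves the regularity theorem. Theorem \ref{thm2} is proved in Section \ref{sec4}, and Theorems \ref{thm1} and \ref{thm3} in Section \ref{sec5}. The appendix contains two elementary lemmas. One of them, Lemma \ref{lem:norm}, implies that with high probability
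\begin{equation}\label{lip}
|H_N^h(\sigma)|\leq CN,\qquad |H_N^h(\sigma)-H_N^h(\tau)|\leq CN\sqrt{d(\sigma,\tau)}\qquad\mbox{for all }\sigma,\tau\in\Sigma_N,
\end{equation}
and likewise for $h_1,h_2$. From now on, unless stated otherwise, $C$ depends only on $\xi$ and the fields. We use Gaussian concentration in the following form: any function of $H_N/N$ that is $1$-Lipschitz in the supremum norm is subgaussian about its mean, with variance parameter $\xi(1)/N$. This applies to pass levels.

\section{Parisi formula}\label{sec2}

\subsection{Vector spins}\label{sub:vector}

For $Q\in\mathcal D_n$, let $\Sigma_N(Q,\varepsilon)$ be the set of $(\sigma^0,\ldots,\sigma^n)$ whose overlap matrix is entrywise within $\varepsilon$ of $Q$. Panchenko \cite[Theorem 2 and Lemma 2]{P18} proved that
\begin{equation}\label{pan}
\lim_{\varepsilon\downarrow0}\lim_{N\to\infty}\frac1N\e\log\sum_{\Sigma_N(Q,\varepsilon)}\exp\sum_{t=0}^n\bigl(a_tH_N(\sigma^t)+b_tNm_N(\sigma^t)\bigr)=\mathcal P(Q,a,b),
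\end{equation}
where the inner limit may be taken as either $\liminf$ or $\limsup$. (The field $b$ is absorbed in the single-spin measure of \cite{P18}.) The sum has at most $2^{(n+1)N}$ terms. Hence $\mathcal G$ exists, is positively homogeneous in $(a,b)$, satisfies $\mathcal G\leq\mathcal P$, and in the same sense
\begin{equation}\label{pan0}
\lim_{\varepsilon\downarrow0}\lim_{N\to\infty}\frac1N\e\max_{\Sigma_N(Q,\varepsilon)}\sum_{t=0}^n\bigl(a_tH_N(\sigma^t)+b_tNm_N(\sigma^t)\bigr)=\mathcal G(Q,a,b).
\end{equation}
We also use the representation
\begin{equation}\label{rpc}
\Phi_0=\e\log\sum_{\alpha}\rho_\alpha\sum_x\exp\Bigl(\sum_tx_t\bigl(b_t+a_tZ_t(\alpha)\bigr)+\la x,Bx\ra\Bigr)
\end{equation}
from \cite[Section 2]{P18}. Here $(\rho_\alpha)$ is a Ruelle cascade, and $Z(\alpha)$ is an independent centered Gaussian process with covariance $\xi'(Q^{\alpha\wedge\alpha'})$.

The second formula allows general covariances. Let $\Xi$ be a convex polynomial on $\R^{D\times D}$ with $\Xi(0)=0$, whose gradient is a nondecreasing map of the cone $S^D_+$ of positive semidefinite matrices into itself. Suppose that for each $\ell$ there is a centered Gaussian field $W_\ell$ on $(\R^D)^\ell$ with covariance $\ell\,\Xi(\ell^{-1}\sum_{i\leq \ell}u_i(u_i')^T)$. Let $P$ be a compactly supported probability measure on $\R^D$. Then
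\begin{align}\label{cm}
\begin{split}
&\lim_{\ell\to\infty}\frac1\ell\e\log\int e^{W_\ell(u)-\frac12\Var W_\ell(u)}\,dP^{\otimes\ell}(u)\\
&=\min_\pi\Bigl\{\e\log\iint e^{\la Z_\pi(\alpha),u\ra-\frac12\Var\la Z_\pi(\alpha),u\ra}\,dP(u)\,d\mathfrak R(\alpha)+\frac12\int_0^1\bigl(\la\pi,\nabla\Xi(\pi)\ra-\Xi(\pi)\bigr)\Bigr\}.
\end{split}
\end{align}
The minimum is over bounded nondecreasing right-continuous paths $\pi:[0,1)\to S_+^D$. The random measure $\mathfrak R$ is the Ruelle cascade whose overlap $\alpha\wedge\alpha'$ is uniform on $[0,1]$, and given $\mathfrak R$, the process $Z_\pi$ is centered Gaussian with covariance $\nabla\Xi(\pi(\alpha\wedge\alpha'))$. This is contained in Chen--Mourrat \cite{CM}, with $t=1/2$ and $q=0$ in their notation. Their Theorem 1.1, with $q'=\nabla\Xi(\pi)/2$, shows that every $\pi$ gives an upper bound, and their Theorem 1.2 shows that some $\pi$ attains it.

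\subsection{Differentiability}

\begin{lemma}\label{lem:hess}
Let $\mu$ be a random finite measure whose total mass has an integrable logarithm. Given $\mu$, let $Z_0(y),\ldots,Z_n(y)$ be jointly Gaussian processes whose means and variances are bounded in absolute value by $c$. Then the Hessian of
\[
v\mapsto\e\log\int\exp\Bigl(\sum_tv_tZ_t(y)\Bigr)d\mu(y)
\]
has norm at most $C(n,c)(1+|v|^2)$.
\end{lemma}

\begin{proof}
Let $\la\cdot\ra_v$ be the associated Gibbs average and $\bar Z_t$ the centered process. The Hessian is the expected Gibbs covariance matrix of $(Z_t)$, so it is enough to bound $\e\la\bar Z_t^2\ra_v$. Gaussian integration by parts gives
\[
\e\la\bar Z_t^2\ra_v\leq c+2c\|v\|_1\e\la|\bar Z_t|\ra_v\leq c+2c\|v\|_1\bigl(\e\la\bar Z_t^2\ra_v\bigr)^{1/2},
\]
and the claim follows.
\end{proof}

We apply this through two standard facts. A convex function is differentiable if it is an infimum of functions whose Hessians have a common, locally uniform, upper bound. It is also differentiable at any point where a differentiable function touches it from above.

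\subsection{A minimax principle}

\begin{lemma}\label{lem:minimax}
For $N$ in an infinite set, let $X_0,\ldots,X_n$ be jointly Gaussian processes on a finite set $\Omega_N$, not necessarily centered, with variances $O(N)$. Suppose that
\[
F(v)=\lim_{N\to\infty}\frac1N\e\log\sum_{\omega\in\Omega_N}\exp\sum_tv_tX_t(\omega)
\]
exists, is differentiable, and satisfies $F(v)\geq u\|v\|_1$ on $(0,\infty)^{n+1}$. Then for every $\varepsilon>0$, with high probability there exists $\omega\in\Omega_N$ with $X_t(\omega)>N(u-\varepsilon)$ for all $t$.
\end{lemma}

\begin{proof}
The function $F(v)-(u-\varepsilon)\|v\|_1-\sum_t\log v_t$ is at least $\sum_t(\varepsilon v_t-\log v_t)$, so it has a minimizer $v$ in the open orthant. At this point $\partial_tF(v)=u-\varepsilon+1/v_t$. Hence, for a small $s>0$ and all $t$,
\[
s(u-\varepsilon)+F(v-se_t)-F(v)<0.
\]
Let $\mathcal Z_N(v)$ denote the partition function. Under the Gibbs measure with parameter $v$, the set $\{X_t\leq N(u-\varepsilon)\}$ has mass at most $e^{sN(u-\varepsilon)}\mathcal Z_N(v-se_t)/\mathcal Z_N(v)$. By Gaussian concentration, $N^{-1}\log\mathcal Z_N\to F$ in probability at both points. So each of these $n+1$ masses tends to zero in probability, and with high probability the sets do not cover $\Omega_N$.
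\end{proof}

\section{Establishing regularity of the landscape}\label{sec3}

In this section $\xi$ is a polynomial, of degree $\bar p$.

\subsection{Planted models}

A sequence of values of $N$ is called \emph{divisible} if each positive integer divides all but finitely many of its terms. An \emph{equipartition} is a partition of $\{1,\ldots,N\}$ into labeled blocks of equal size.

Let $k_J\mid k_{J-1}\mid\cdots\mid k_0$ be positive integers, and let $\mathcal I_0$ be an equipartition into $k_0$ blocks. Merging its blocks in consecutive groups gives equipartitions $\mathcal I_j$ into $k_j$ blocks. Let $E_j$ be the orthogonal projection of $\R^N$ that averages over the blocks of $\mathcal I_j$, and let $z(\sigma)\in[-1,1]^{k_0}$ list the averages of $\sigma$ over the blocks of $\mathcal I_0$. Put
\[
\Psi(c,a)=\xi(c+a)-\xi(c)-\xi'(c)a.
\]
The \emph{band field} of $\mathcal I_0$ is the centered Gaussian process with covariance
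\begin{equation}\label{band}
\e X_N(\sigma)X_N(\tau)=\frac NJ\sum_{j=1}^J\Psi\Bigl(\frac{\la E_j\sigma,E_j\tau\ra}N,\frac{\la\sigma-E_j\sigma,\tau-E_j\tau\ra}N\Bigr).
\end{equation}
It is constructed below from projections of Gaussian tensors, which shows that its variance is at most $N\xi(1)$. A \emph{planted model} is a Hamiltonian of the form $Nf(z(\sigma))+X_N(\sigma)$, with $f$ continuous on $[-1,1]^{k_0}$.

\begin{theorem}\label{thm4}
Let $k\geq1$ and $0<\varepsilon<1$. For each $N$ in a divisible sequence, let $\mathcal I$ be an equipartition into $k$ blocks that is an arbitrary measurable function of the disorder. Then there exist a subsequence, integers $k=k_J\mid\cdots\mid k_0$, and a finite set $\mathfrak F$ of continuous functions on $[-1,1]^{k_0}$, such that the following holds for each $N$ in the subsequence. On an extension of the probability space there are a random equipartition $\mathcal I_0$ with $\mathcal I_J=\mathcal I$, a random $f\in\mathfrak F$, and a process $X_N$, such that
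\begin{itemize}
\item[$(i)$] conditionally on $(\mathcal I_0,f)$, the process $X_N$ is the band field of $\mathcal I_0$;
\item[$(ii)$] with probability at least $1-\varepsilon$,
\[
\max_{\sigma\in\Sigma_N}\bigl|H_N(\sigma)-Nf(z(\sigma))-X_N(\sigma)\bigr|\leq\varepsilon N.
\]
\end{itemize}
\end{theorem}

\subsection{Two estimates}

Let $\mathcal E$ be the direct sum of the spaces $(\R^N)^{\otimes p}$ over even $2\leq p\leq\bar p$, with Euclidean norm $|\cdot|$. For $T\in\mathcal E$, write
\[
T(x)=\sum_pc_pN^{-(p-1)/2}\la T^{(p)},x^{\otimes p}\ra,\qquad \|T\|=\max_p\max_{|u_1|=\cdots=|u_p|=1}\la T^{(p)},u_1\otimes\cdots\otimes u_p\ra.
\]
Then $H_N(x)=G(x)$, where $G$ is standard Gaussian in $\mathcal E$. For an orthogonal projection $E$ of $\R^N$, define an orthogonal projection $\Pi_E$ of $\mathcal E$, acting on tensors of order $p$ by
\[
\Pi_E=E^{\otimes p}+\sum_{l=1}^pE^{\otimes(l-1)}\otimes(1-E)\otimes E^{\otimes(p-l)}.
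\]
We have $\|\Pi_ET\|\leq(\bar p+1)\|T\|$ and
\begin{equation}\label{taylor}
(\Pi_ET)(x)=T(Ex)+\la\nabla T(Ex),x-Ex\ra.
\end{equation}
If $Z_1,\ldots,Z_J$ are independent standard Gaussians in $\mathcal E$, then $J^{-1/2}\sum_j((1-\Pi_{E_j})Z_j)(\sigma)$ has covariance \eqref{band}.

The first lemma shows that a tensor annihilated by $\Pi_E$ is controlled by a quadratic form of low rank.

\begin{lemma}\label{lem:quad}
Let $\Pi_ED=0$ and $\kappa>0$. There is an orthogonal projection $P$ of $\R^N$, depending measurably on $D$ and of rank at most $\bar p|D|^2/(\kappa^2N)$, such that
\[
|D(\sigma)|\leq CN^{-1/2}\|D\|\,|P(\sigma-E\sigma)|^2+C\kappa N\qquad\mbox{for all }\sigma\in\Sigma_N.
\]
\end{lemma}

\begin{proof}
For $u\in\R^N$, contract $D^{(p)}$ with $u$ in its $l$th slot, take the squared Euclidean norm, and sum over $p$ and $l$. This defines a nonnegative quadratic form in $u$ with trace at most $\bar p|D|^2$. Let $P$ project onto its eigenvectors with eigenvalue above $\kappa^2N$. The rank bound follows. If $Pu=0$, each of the contractions has norm at most $\kappa\sqrt N|u|$.

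Put $y=\sigma-E\sigma$. Expanding $\sigma^{\otimes p}$ according to the first two slots in which $y$ appears,
\[
(1-\Pi_E)\sigma^{\otimes p}=\sum_{l<l'}(E\sigma)^{\otimes(l-1)}\otimes y\otimes(E\sigma)^{\otimes(l'-l-1)}\otimes y\otimes\sigma^{\otimes(p-l')}.
\]
All factors have norm at most $\sqrt N$. Replacing both copies of $y$ by $Py$ changes the inner product of a term with $D^{(p)}$ by at most $2\kappa N^{(p+1)/2}$. After the replacement, that inner product is at most $\|D\|\,|Py|^2N^{(p-2)/2}$ in absolute value. Multiply by $|c_p|N^{-(p-1)/2}$ and sum.
\end{proof}

The second lemma restores independence after a bounded amount of information has been revealed.

\begin{lemma}\label{lem:transport}
Let $Y$ be standard Gaussian in $\mathcal E$ and independent of a random vector $W$. Let $\Theta$ be a random variable with at most $e^L$ values, and let $\Pi$ be an orthogonal projection of $\mathcal E$ determined by $\Theta$. There is a standard Gaussian $Z$, which is a function of $(W,\Theta,Y)$ and of an independent uniform random variable, such that $Z$ is independent of $(W,\Theta,\Pi Y)$ and
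\[
\e|(1-\Pi)(Y-Z)|^2\leq2L.
\]
\end{lemma}

\begin{proof}
The expected relative entropy of the law of $Y$ given $(W,\Theta)$, with respect to the standard Gaussian measure, is the mutual information $I(Y;\Theta\mid W)\leq L$. By the chain rule, the same bound holds for the law of $(1-\Pi)Y$ given $(W,\Theta,\Pi Y)$, with respect to the standard Gaussian measure on the range of $1-\Pi$. By Talagrand's inequality \cite{T96}, the squared $L^2$ transport distance to a standard Gaussian measure is at most twice the relative entropy. Choose optimal couplings measurably in the conditioning variables \cite[Corollary 5.22]{Vi}, and use them to sample $(1-\Pi)Z$. Let $\Pi Z$ be an independent standard Gaussian on the range of $\Pi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}

Let $J$ be a large integer, to be chosen depending only on $\varepsilon$ and $\xi$, and put $\kappa=\varepsilon/(4J^4)$. On an extended space write
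\[
G=J^{-1/2}(Y_1+\cdots+Y_J)
\]
with independent standard Gaussians $Y_j$. Let $\omega_1,\ldots,\omega_J$ be independent uniform random variables, independent of $(Y_j)$.

\medskip\noindent\emph{Step 1: the construction.}
We proceed through $j=J,J-1,\ldots,1$, starting from $\Theta_J=\mathcal I_J=\mathcal I$. At the start of stage $j$ we have
\[
\Theta_j=(\mathcal I_j,f_{j+1},\ldots,f_J),
\]
a function of $Y_1,\ldots,Y_J$. Here $\mathcal I_j$ is an equipartition into $k_j$ blocks, and each $f_i$ belongs to a finite set. The number $k_j$ and the finite sets are nonrandom and do not depend on $N$. So $\Theta_j$ has at most $e^{L_jN}$ values, for a constant $L_j$. Write $\Pi_j=\Pi_{E_j}$, and let $\mathcal F_j$ be the $\sigma$-field generated by
\[
Y_1,\ldots,Y_{j-1},\qquad\Theta_j,\qquad\Pi_jY_j.
\]
Lemma \ref{lem:transport}, applied with $\omega_j$, gives a standard Gaussian $Z_j$ independent of $\mathcal F_j$ such that
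\[
D_j=(1-\Pi_j)(Y_j-Z_j)\qquad\mbox{satisfies}\qquad\e|D_j|^2\leq2L_jN.
\]
Set $d_j=\lceil2\bar pL_j/\kappa^3\rceil$. Let $P_j$ be the projection given by Lemma \ref{lem:quad} for $D_j$ if its rank is at most $d_j$, and let $P_j=0$ otherwise. By Markov's inequality, the second case has probability at most $\kappa$.

Next we single out the directions of $P_j$ that can be predicted from $\mathcal F_j$. Let $\lambda_{j,1}\geq\lambda_{j,2}\geq\cdots$ be the eigenvalues of $\bar P_j=\e[P_j\mid\mathcal F_j]$, padded with zeros. Their sum is at most $d_j$. Pass to a subsequence along which $\e\lambda_{j,l}$ converges for every $l$. The limits are summable, so there is a constant $r_j$ with
\begin{equation}\label{tail}
\sum_{l>r_j}\lim_{N\to\infty}\e\lambda_{j,l}\leq\kappa.
\end{equation}
Let $V_j\subset\R^N$ be spanned by the first $r_j$ eigenvectors of $\bar P_j$ and by all gradients $\nabla Y_j(E_jx)$, $x\in\R^N$. These gradients are determined by $\Theta_j$ and $\Pi_jY_j$. They are the values of a polynomial map of degree less than $\bar p$ in $k_j$ variables. Hence $V_j$ is $\mathcal F_j$-measurable, and $\dim V_j\leq r_j+(k_j+1)^{\bar p}$.

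By Lemma \ref{lem:refine}, we can split every block of $\mathcal I_j$ into the same constant number of equal parts, in an $\mathcal F_j$-measurable way, so that the resulting equipartition $\mathcal I_{j-1}$ satisfies
\begin{equation}\label{fine}
|P_{V_j}(\sigma-E_{j-1}\sigma)|\leq\kappa\sqrt N\qquad\mbox{for all }\sigma\in\Sigma_N.
\end{equation}
Here $P_{V_j}$ is the orthogonal projection onto $V_j$.

By Lemma \ref{lem:norm}, $\|Y_j\|\leq C\sqrt N$ with high probability. On this event, the restriction of $N^{-1}(\Pi_jY_j)(\cdot)$ to vectors that are constant on the blocks of $\mathcal I_{j-1}$ is a $C$-bounded, $C$-Lipschitz function on $[-1,1]^{k_{j-1}}$. Fix a finite $\kappa$-net, in the supremum norm, of the set of all such functions. Let $f_j$ be an element of the net closest to this restriction. This defines $\Theta_{j-1}$, which is $\mathcal F_j$-measurable, and completes stage $j$.

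At the end, regard each $f_j$ as a function of $z(\sigma)$, and set
\[
f=J^{-1/2}\sum_{j=1}^Jf_j,\qquad X_N(\sigma)=J^{-1/2}\sum_{j=1}^J\bigl((1-\Pi_j)Z_j\bigr)(\sigma).
\]
Then $f$ belongs to a finite set $\mathfrak F$ that does not depend on $N$.

\medskip\noindent\emph{Step 2: independence.}
Let $\mathcal F_j'$ be generated by $\mathcal F_j$ and $\omega_1,\ldots,\omega_{j-1}$. Everything constructed at the stages $i<j$ is a function of $Y_1,\ldots,Y_{j-1}$, $\Theta_{j-1}$ and $\omega_1,\ldots,\omega_{j-1}$, and so is $\mathcal F_j'$-measurable. The variables $\omega_1,\ldots,\omega_{j-1}$ are independent of $(Y_1,\ldots,Y_J,\omega_j)$. Consequently
\begin{equation}\label{indep}
Z_j\mbox{ is independent of }\mathcal F_j',\qquad\e[P_j\mid\mathcal F_j']=\bar P_j.
\end{equation}
In particular, $Z_j$ is independent of $(\Theta_0,Z_1,\ldots,Z_{j-1})$ for every $j$. Thus $\Theta_0,Z_1,\ldots,Z_J$ are independent, which proves $(i)$.

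\medskip\noindent\emph{Step 3: the errors lie in nearly orthogonal directions.}
Define
\[
U_j=P_j(1-P_{V_j})(1-E_{j-1}),
\]
a contraction of rank at most $d_j$. For $i<j$, the matrix $B=(1-P_{V_j})(1-E_{j-1})U_i^T$ is an $\mathcal F_j'$-measurable contraction of rank at most $d_i$. Its range is orthogonal to the first $r_j$ eigenvectors of $\bar P_j$. By \eqref{indep},
\[
\e\|U_jU_i^T\|_{\rm op}^2\leq\e\tr(B^TP_jB)=\e\tr(B^T\bar P_jB)\leq\sum_{l=r_j+1}^{r_j+d_i}\e\lambda_{j,l}.
\]
Although $d_i$ was chosen after $r_j$, it does not depend on $N$. So by \eqref{tail} the last sum is at most $\kappa+o(1)$. Therefore, outside an event of probability $J^4\kappa+o(1)$, we have $\|U_jU_i^T\|_{\rm op}\leq1/J$ for all $i\neq j$. The block matrix $(U_jU_i^T)_{j,i}$ then has norm at most $2$, and so does $\sum_jU_j^TU_j$. Now write
\[
P_j(\sigma-E_j\sigma)=P_j(E_{j-1}-E_j)\sigma+P_jP_{V_j}(\sigma-E_{j-1}\sigma)+U_j\sigma.
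\]
The projections $E_{j-1}-E_j$ are mutually orthogonal. Using \eqref{fine}, we obtain for all $\sigma\in\Sigma_N$
\begin{equation}\label{bessel}
\sum_{j=1}^J|P_j(\sigma-E_j\sigma)|^2\leq3\bigl(N+J\kappa^2N+2N\bigr)\leq12N.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
For large $N$, the following hold together with probability at least $1-\varepsilon$: the bound \eqref{bessel}; every $P_j$ is the projection of Lemma \ref{lem:quad}; and $\|Y_j\|,\|Z_j\|\leq C\sqrt N$ for all $j$. On this event $\|D_j\|\leq C\sqrt N$, so Lemma \ref{lem:quad} and \eqref{bessel} give
\[
\sum_{j=1}^J|D_j(\sigma)|\leq CN+CJ\kappa N\leq CN.
\]
The vector $\nabla Y_j(E_j\sigma)$ lies in $V_j$ and has norm at most $C\sqrt N$. By \eqref{taylor} and \eqref{fine},
\[
\bigl|(\Pi_jY_j)(\sigma)-(\Pi_jY_j)(E_{j-1}\sigma)\bigr|=\bigl|\la\nabla Y_j(E_j\sigma),\sigma-E_{j-1}\sigma\ra\bigr|\leq C\kappa N,
\]
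and hence $|(\Pi_jY_j)(\sigma)-Nf_j(z(\sigma))|\leq C\kappa N$. Since $Y_j=\Pi_jY_j+(1-\Pi_j)Z_j+D_j$, summing over $j$ yields
\[
\bigl|H_N(\sigma)-Nf(z(\sigma))-X_N(\sigma)\bigr|\leq CN/\sqrt J.
\]
The constant $C$ depends only on $\xi$. Taking $J\geq(C/\varepsilon)^2$ proves $(ii)$.\qed

\section{Establishing short paths}\label{sec4}

Fix $0<\delta<1$. A \emph{chain} with $n$ steps is a sequence $\sigma^0,\ldots,\sigma^n$ with $d(\sigma^{t-1},\sigma^t)\leq\delta$ for all $t$. Its \emph{level} is $\min_tH_N^h(\sigma^t)/N$. Let $\Lambda_{N,n}(\sigma,\tau)$ be the highest level of a chain with $n$ steps from $\sigma$ to $\tau$. Repetitions are allowed, so this is nondecreasing in $n$. We write $\tilde\Lambda_{N,n}$ for the same quantity in a planted model. Put $n_N=\lfloor N^{1/3}\rfloor$. In the first two subsections $\xi$ is a polynomial.

\subsection{Chains in a planted model}

\begin{proposition}\label{prop:planted}
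Fix $k_J\mid\cdots\mid k_0$ and $f$, and consider the planted model $\tilde H_N=Nf(z(\cdot))+X_N$. Let $\sigma,\tau\in\Sigma_N$ be constant on the blocks of $\mathcal I_0$, with $z(\sigma)$ and $z(\tau)$ not depending on $N$. If $n_N'\to\infty$ along a divisible sequence, then
\[
\bigl(\tilde\Lambda_{N,n_N+2}(\sigma,\tau)-\tilde\Lambda_{N,n_N'}(\sigma,\tau)\bigr)^+\to0\qquad\mbox{in probability}.
\]
\end{proposition}

\begin{proof}
Let $u_*$ be the limit superior of $\e\tilde\Lambda_{N,n_N+2}(\sigma,\tau)$ over multiples of $k_0$. It is finite. Fix $\varepsilon>0$. By concentration, $\tilde\Lambda_{N,n_N+2}(\sigma,\tau)\leq u_*+\varepsilon$ with high probability. It is therefore enough to find integers $\nu$ and $n$ such that
\begin{equation}\label{goal}
\p\bigl(\tilde\Lambda_{\ell\nu,n}(\sigma,\tau)\geq u_*-2\varepsilon\bigr)\to1\qquad\mbox{as }\ell\to\infty,
\end{equation}
because all large terms of a divisible sequence are multiples of $\nu$.

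\medskip\noindent\emph{Step 1: fixing the shape.}
In the system of size $\nu$, take $n=n_\nu+2$. Sort the chains with $n$ steps from $\sigma$ to $\tau$ according to their overlap matrix $Q$ and their block averages $z^0,\ldots,z^n$. There are at most $(\nu+1)^{(n+1)^2+k_0(n+1)}=e^{o(\nu)}$ classes. The highest level within a class is subgaussian with variance parameter $\xi(1)/\nu$. So the expected maximum over classes exceeds the largest of their expectations by $o(1)$. We can thus fix a large $\nu$ and a class $\mathcal A$ such that
\begin{equation}\label{class}
\e\max_{\mathcal A}\min_t\tilde H_\nu(\sigma^t)\geq\nu(u_*-\varepsilon).
\end{equation}

\medskip\noindent\emph{Step 2: comparison with larger systems.}
Let $N=\ell\nu$. View the sites as $\ell$ copies of $\{1,\ldots,\nu\}$, each block being the union of its $\ell$ copies. Concatenating $x_1,\ldots,x_\ell\in\mathcal A$ gives a chain $\sigma^0,\ldots,\sigma^n$ in $\Sigma_N$ from $\sigma$ to $\tau$, with the same $Q$ and $z^0,\ldots,z^n$. Define
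\[
X_t(x_1,\ldots,x_\ell)=\tilde H_N(\sigma^t)=Nf(z^t)+X_N(\sigma^t).
\]
For any two such chains, the numbers $C^j_{st}=\la E_j\sigma^s,E_j\sigma'^t\ra/N$ are the same, since they are determined by $z^s$ and $z^t$. The matrix $C^j$ is positive semidefinite.

Encode $x=(x^0,\ldots,x^n)\in\mathcal A$ by the vector $u\in\R^D$, $D=\nu J(n+1)$, with components
\[
u^{j,t}=\nu^{-1/2}(x^t-E_jx^t)\in\R^\nu.
\]
For $S\in\R^{D\times D}$, let $S^j_{st}$ be the trace of the $\nu\times\nu$ block of $S$ in position $((j,s),(j,t))$. For $v\in(0,\infty)^{n+1}$, put
\[
\Xi_v(S)=\frac\nu J\sum_{j=1}^J\sum_{s,t=0}^nv_sv_t\Psi(C^j_{st},S^j_{st}).
\]
By \eqref{band}, the process $\sum_tv_tX_t$ on $\mathcal A^\ell$ has covariance $\ell\,\Xi_v(\ell^{-1}\sum_iu_i(u_i')^T)$. Since $\xi$ is convex on $\R$, so is $\Xi_v$ on $\R^{D\times D}$. Hence this covariance is at most $\sum_i\Xi_v(u_i(u_i')^T)$, which is the covariance of a sum of $\ell$ independent copies of the process at size $\nu$. The two processes have the same mean. They also have the same variance, because
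\begin{equation}\label{self}
\la u^{j,s},u^{j,t}\ra=Q_{st}-C^j_{st}\qquad\mbox{on }\mathcal A.
\end{equation}
Slepian's inequality and \eqref{class} give
\begin{equation}\label{slepian}
\frac1N\e\max_{\mathcal A^\ell}\sum_tv_tX_t\geq\frac1\nu\e\max_{\mathcal A}\sum_tv_t\tilde H_\nu(\sigma^t)\geq(u_*-\varepsilon)\|v\|_1.
\end{equation}

\medskip\noindent\emph{Step 3: from weighted sums to the minimum.}
We check that \eqref{cm} applies to $\Xi_v$, with $P$ the law of $u$ for a uniform element of $\mathcal A$. The polynomial $\Psi(c,a)$ has nonnegative coefficients and is divisible by $a^2$. So $\Xi_v(0)=0$. By the Schur product theorem, $\Xi_v$ defines a covariance on $(\R^D)^\ell$, and $\nabla\Xi_v$ is a nondecreasing map of $S_+^D$ into itself. By \eqref{self}, the variance on the left side of \eqref{cm} is constant on the support of $P^{\otimes\ell}$. It follows that the limit $F(v)$ of Lemma \ref{lem:minimax} exists for $\Omega_N=\mathcal A^\ell$. Moreover, $\nu F(v)$ differs from the right side of \eqref{cm} by a polynomial in $v$ of degree at most two.

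Let $D_v$ be the diagonal matrix that multiplies $u^{j,t}$ by $v_t$. Then
\[
\nabla\Xi_v(S)=D_v\nabla\Xi_{(1,\ldots,1)}(S)D_v,
\]
and each $\nu\times\nu$ block of this matrix is a multiple of the identity. So for fixed $\pi$, the field $\la Z_\pi(\alpha),u\ra$ can be realized as a linear function of $v$. By \eqref{self}, its variance is a quadratic form in $v$ that does not depend on $u$ or $\alpha$. The last integral in \eqref{cm} is also a quadratic form in $v$. By Lemma \ref{lem:hess}, the expression being minimized is differentiable in $v$ for each $\pi$. Since the minimum is attained, the convex function $F$ is touched from above by a differentiable function at every point, and is therefore differentiable.

By \eqref{slepian}, $F(v)\geq(u_*-\varepsilon)\|v\|_1$. Lemma \ref{lem:minimax} now gives \eqref{goal}.
\end{proof}

\subsection{Chains between arbitrary configurations}

\begin{proposition}\label{prop:round}
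If $n_N'\to\infty$ along a divisible sequence, then
\[
\max_{\sigma,\tau\in\Sigma_N}\bigl(\Lambda_{N,n_N}(\sigma,\tau)-\Lambda_{N,n_N'}(\sigma,\tau)\bigr)^+\to0\qquad\mbox{in probability}.
\]
\end{proposition}

\begin{proof}
Otherwise, there are $c\in(0,1)$ and a subsequence along which the maximum exceeds $c$ with probability at least $c$. Let $(\sigma,\tau)$ be a maximizing pair. Order the sites according to the value of $(\sigma_i,\tau_i)$, and cut the list into $k$ equal blocks. Call this equipartition $\mathcal I$. The pair is constant on all but at most three blocks. So there are $\bar\sigma,\bar\tau\in\Sigma_N$, constant on all blocks, within distance $3/k$ of $\sigma,\tau$.

Choose $k$ so that $3/k\leq\delta$ and $C\sqrt{3/k}\leq c/4$, with $C$ as in \eqref{lip}. Adding one step at each end of a chain passes from one pair of endpoints to the other, and lowers the level by at most $c/4$. Hence, with probability at least $c-o(1)$,
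\[
\Lambda_{N,n_N+2}(\bar\sigma,\bar\tau)-\Lambda_{N,n_N'-2}(\bar\sigma,\bar\tau)\geq c/2.
\]

Apply Theorem \ref{thm4} to $\mathcal I$ with $\varepsilon=c/8$. The term $hm_N(\sigma)$ is a function of $z(\sigma)$, and we add it to $f$. With probability at least $c/2$, the resulting planted model has a pair, constant on the blocks of $\mathcal I_0$, for which
\[
\tilde\Lambda_{N,n_N+2}-\tilde\Lambda_{N,n_N'-2}\geq c/4.
\]
Now condition on $(\mathcal I_0,f)$. Up to a permutation of the sites, there are at most $|\mathfrak F|$ possible planted models, and each has $4^{k_0}$ such pairs. By Proposition \ref{prop:planted}, the conditional probability of the last event tends to zero uniformly. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Define
\[
\Delta_N(K,A)=\max_{\sigma,\tau}\bigl(\Gamma_N^{N^A}(\sigma,\tau)-\Gamma_N^{KN}(\sigma,\tau)\bigr),\qquad\Delta(K,A)=\limsup_{N\to\infty}\e\Delta_N(K,A).
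\]
We claim that $\Delta(K,A)\to0$ as $K\to\infty$, for each $A>1$. This implies the theorem. Indeed, $K'N\leq N^2$ for large $N$, so $\Delta(K,A)\leq\Delta(K',A)+\Delta(K,2)$. Letting $K'\to\infty$ gives $\Delta(K,A)\leq\Delta(K,2)$. Choose $K$ with $\Delta(K,2)<\varepsilon/2$, and apply Gaussian concentration to $\Delta_N(K,A)$.

Suppose that the claim fails for some $A$. Removing the terms with $p>\bar p$ from the Hamiltonian changes $\Delta(K,A)$ by at most $2(2\log2\sum_{p>\bar p}c_p^2)^{1/2}$, uniformly in $K$. We may therefore assume that $\xi$ is a polynomial and that $\Delta(K,A)>2c>0$ for all $K$.

We first arrange divisibility. For each $i$, choose $\hat N\geq i\cdot i!$ with $\e\Delta_{\hat N}(i+1,A)\geq2c$, and let $N=N_i$ be the largest multiple of $i!$ not exceeding $\hat N$. Then $N/\hat N\to1$. Build $H_N$ from the couplings among the first $N$ sites. By Lemma \ref{lem:norm},
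\[
\e\max_{\sigma\in\Sigma_{\hat N}}\Bigl|\frac{H_{\hat N}^h(\sigma)}{\hat N}-\frac{H_N^h(\sigma_1,\ldots,\sigma_N)}N\Bigr|\to0.
\]
A path in $\Sigma_{\hat N}$ projects to a path in $\Sigma_N$. Conversely, a path between the projections of two configurations lifts to a path between them with at most $\hat N$ additional steps. Hence $\e\Delta_N(i,A+1)\geq2c-o(1)$, and by concentration
\begin{equation}\label{contra}
\Delta_N(i,A+1)\geq c
\end{equation}
with high probability along the divisible sequence $N=N_i$.

Fix $\delta$ with $C\sqrt\delta<c/2$, where $C$ is as in \eqref{lip}. Take $n_N'=\lfloor\min(i/2,\log N)\rfloor$, and let $\rho_N$ be the maximum in Proposition \ref{prop:round}. Given any chain with $\ell$ steps, cut it into $\lceil\ell/n_N\rceil$ segments of at most $n_N$ steps. Replace each segment by an optimal chain with $n_N'$ steps between the same endpoints. This lowers the level by at most $\rho_N$. For large $N$, the new number of steps is at most
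\[
n_N'\lceil\ell/n_N\rceil\leq\max\bigl(\ell N^{-1/4},2n_N'\bigr).
\]
A path of length at most $N^{A+1}$ is a chain. After $r=\lceil4(A+1)\rceil$ such rounds it becomes a chain with at most $2n_N'\leq i$ steps. Joining consecutive terms by shortest paths in the cube gives a path of length at most $iN$, and by \eqref{lip} this lowers the level by at most $C\sqrt\delta$. Thus, with high probability,
\[
\Delta_N(i,A+1)\leq r\rho_N+c/2.
\]
Since $\rho_N\to0$ in probability, this contradicts \eqref{contra}.\qed

\section{Establishing the formula for the barrier}\label{sec5}

\subsection{Sequences of bounded length}

Fix $q$, $\delta$ and $\lambda$, and write $V=V_q(\delta,\lambda)$. Define the \emph{deficit} of a pair and the \emph{score} of a sequence by
\begin{align*}
\mathrm{def}(\sigma,\tau)&=M(h_1)+M(h_2)-\frac{H_N^{h_1}(\sigma)+H_N^{h_2}(\tau)}N,\\
\mathrm{sc}(\sigma^0,\ldots,\sigma^n)&=\min_t\frac{X_t}N,\qquad\mbox{where }X_t=H_N^h(\sigma^t)-\lambda N\,\mathrm{def}(\sigma^0,\sigma^n).
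\end{align*}
By \eqref{pan0}, the expression optimized in the definition of $V$ is the limiting maximum of $\sum_tw_tX_t/N$ over sequences with overlap matrix near $Q$. In particular $V\leq M(h)$. Also $V>-\infty$, because $\mathcal D_n(\delta,q)$ is nonempty for large $n$.

\begin{proposition}\label{prop:bounded}
Let $\varepsilon>0$.
\begin{itemize}
\item[$(i)$] For every $n$, with high probability all sequences with overlap matrix in $\mathcal D_n(\delta,q)$ have score at most $V+\varepsilon$.
\item[$(ii)$] For some $n$, with high probability there is a sequence with score at least $V-\varepsilon$ whose overlap matrix is entrywise within $\varepsilon$ of $\mathcal D_n(\delta,q)$.
\end{itemize}
\end{proposition}

\begin{proof}
$(i)$ For each $Q\in\mathcal D_n(\delta,q)$, the definition of $V$ and \eqref{pan0} provide a probability vector $w$ and a radius $\varepsilon_Q>0$ such that
\[
\limsup_{N\to\infty}\frac1N\e\max_{\Sigma_N(Q,\varepsilon_Q)}\sum_tw_tX_t\leq V+\varepsilon/2.
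\]
The score is at most $\sum_tw_tX_t/N$. Finitely many of these neighborhoods cover the compact set $\mathcal D_n(\delta,q)$, and Gaussian concentration finishes the proof.

$(ii)$ Choose $n$ and $Q$ for which the infimum over $w$ is at least $V-\varepsilon/2$. For $v\in(0,\infty)^{n+1}$, put
\begin{gather*}
a(v)=v+\lambda\|v\|_1(e_0+e_n),\qquad b(v)=hv+\lambda\|v\|_1(h_1e_0+h_2e_n),\\
F(v)=\mathcal P(Q,a(v),b(v))-\lambda\|v\|_1\bigl(M(h_1)+M(h_2)\bigr).
\end{gather*}
Let $\Omega_N=\Sigma_N(Q,\varepsilon_N)$, with $\varepsilon_N\to0$ slowly enough. By \eqref{pan} and a diagonal argument, the limit in Lemma \ref{lem:minimax} equals $F(v)$ for rational $v$. Since the free energies are uniformly Lipschitz in $v$, this holds for all $v$. In particular $F$ is convex.

On the orthant, $a(v)$ and $b(v)$ are linear in $v$. By \eqref{rpc} and Lemma \ref{lem:hess}, the Hessian of $\Phi_0$ in $v$ is locally bounded, uniformly in $B,r,(\zeta_j),(Q^j)$. The other terms in the definition of $\mathcal P$ are concave in $v$, because $\theta(Q^{j+1})\geq\theta(Q^j)$ by the Schur product theorem. So $F$ is differentiable. Finally, $\mathcal P\geq\mathcal G$ and homogeneity give $F(v)\geq(V-\varepsilon/2)\|v\|_1$. Lemma \ref{lem:minimax} yields the required sequence.
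\end{proof}

\subsection{Comparison of pairs of peaks}

Proposition \ref{prop:bounded} produces one well connected pair. The next result transfers the conclusion to every pair.

\begin{proposition}\label{prop:alike}
Let $q$ be admissible and $\varepsilon>0$. There exists $\eta>0$ such that, for any sequence $L=L_N\geq N$, with high probability
\[
\Gamma_N^{L+4N}(\sigma,\tau)\geq\Gamma_N^L(\sigma',\tau')-\varepsilon\qquad\mbox{for all }(\sigma,\tau),(\sigma',\tau')\in S_N(q,\eta).
\]
\end{proposition}

We first bound the expected number of nearly maximal pairs. Let $O\subset\Sigma_N^2$ be an orbit under permutations of the sites. Write $H_N(\sigma)=\la g,\phi(\sigma)\ra$, with $g$ a finite-dimensional standard Gaussian vector. For $s=(\sigma,\tau)\in O$, put $\psi(s)=\phi(\sigma)+\phi(\tau)$, and define the convex set
\[
\mathcal C_s(\eta)=\bigl\{g:\ \la g,\psi(s)\ra\geq\la g,\psi(s')\ra-\eta N\mbox{ for all }s'\in O\bigr\}.
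\]
Below, $o_\eta(1)$ denotes a quantity, not depending on $N$ or $O$, that tends to zero with $\eta$.

\begin{lemma}\label{lem:count}
We have $\sum_{s\in O}\p(g\in\mathcal C_s(\eta))\leq256\,e^{o_\eta(1)N}$.
\end{lemma}

\begin{proof}
Let $u=\sqrt\eta<1$. Call $s,s'\in O$ neighbors if $|\psi(s)-\psi(s')|^2\leq2uN$. Fix $p$ with $c_p\neq0$. For $s=(\sigma,\tau)$ and $s'=(\sigma',\tau')$, let $P$ be the projection onto the orthogonal complement of $\{\sigma,\tau\}$. Applying $P^{\otimes p}$ and using that $p$ is even,
\[
|\psi(s)-\psi(s')|^2\geq\frac{c_p^2}{N^{p-1}}\bigl|\sigma^{\otimes p}+\tau^{\otimes p}-\sigma'^{\otimes p}-\tau'^{\otimes p}\bigr|^2\geq\frac{c_p^2}{N^{p-1}}\bigl(|P\sigma'|^{2p}+|P\tau'|^{2p}\bigr).
\]
So if $s'$ is a neighbor of $s$, then $\sigma'$ and $\tau'$ are within $o_\eta(1)\sqrt N$ of the span of $\sigma$ and $\tau$. Vectors in this span are constant on the at most four sets of sites determined by $(\sigma_i,\tau_i)$. Taking signs, each of $\sigma',\tau'$ is within distance $d\leq o_\eta(1)$ of one of at most $16$ configurations. Hence each $s$ has at most $\mathcal N=256\,e^{o_\eta(1)N}$ neighbors.

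Let $\mathcal B_s$ be the set of $g$ for which all maximizers of $\la g,\psi(\cdot)\ra$ on $O$ are neighbors of $s$. Any $g$ lies in at most $\mathcal N$ of these sets, so by symmetry $\p(g\in\mathcal B_s)\leq\mathcal N/|O|$. The quantity $|\psi(s)|^2$ is constant on $O$ and at most $4\xi(1)N$. If $g\in\mathcal C_s(\eta)$, then
\[
\la g+u\psi(s),\psi(s)-\psi(s')\ra\geq-\eta N+\frac u2|\psi(s)-\psi(s')|^2,
\]
which is positive unless $s'$ is a neighbor of $s$. Thus $g+u\psi(s)\in\mathcal B_s$. The Gaussian shift formula and H\"older's inequality give
\[
\p(g\in\mathcal C_s(\eta))\leq\p\bigl(g+u\psi(s)\in\mathcal B_s\bigr)\leq\p(g\in\mathcal B_s)^{1-u}e^{u|\psi(s)|^2/2}.
\]
The sum over $s$ is at most $\mathcal N|O|^ue^{2u\xi(1)N}$, and $|O|\leq4^N$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:alike}]
With high probability, every $(\sigma,\tau)\in S_N(q,\eta)$ satisfies
\[
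u\,m_N(\sigma)=\frac{H_N^{h_1+u}(\sigma)-H_N^{h_1}(\sigma)}N\leq M(h_1+u)-M(h_1)+2\eta\qquad\mbox{for }u=\pm\sqrt\eta.
\]
Since $M$ is differentiable, $|m_N(\sigma)-M'(h_1)|\leq o_\eta(1)$. Likewise $|m_N(\tau)-M'(h_2)|\leq o_\eta(1)$. The two magnetizations and the overlap determine the empirical law of $(\sigma_i,\tau_i)$. As $q$ is admissible, the values $M'(h_1),M'(h_2),q$ correspond to a probability law on $\{-1,+1\}^2$. Fix nonrandom orbits $O=O_N$ whose empirical laws converge to it.

With high probability, every pair in $S_N(q,\eta)$ is then within distance $o_\eta(1)$, in each component, of some $s\in O$. By \eqref{lip}, the deficit of $s$ is at most $o_\eta(1)$, while all deficits are at least $-\eta$. The field terms are constant on $O$. So $g\in\mathcal C_s(\eta')$ for a nonrandom $\eta'=o_\eta(1)$.

A standard Gaussian measure conditioned on a convex set satisfies the Gaussian concentration inequality with the same constant; see \cite[Chapter 2]{Le}. Therefore
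\[
\p\Bigl(\bigl|\Gamma_N^{L+2N}(s)-\mu_N\bigr|>\varepsilon/4\ \Big|\ g\in\mathcal C_s(\eta')\Bigr)\leq2\exp\Bigl(-\frac{\varepsilon^2N}{32\,\xi(1)}\Bigr),
\]
where the conditional mean $\mu_N$ does not depend on $s\in O$, by symmetry. Take $\eta$ small. By Lemma \ref{lem:count} and a union bound, with high probability $|\Gamma_N^{L+2N}(s)-\mu_N|\leq\varepsilon/4$ for all $s\in O$ with $g\in\mathcal C_s(\eta')$.

Let $s,s'\in O$ be close to $(\sigma,\tau),(\sigma',\tau')$ as above. Extending paths at both ends and using \eqref{lip}, we get
\[
\Gamma_N^{L+4N}(\sigma,\tau)\geq\Gamma_N^{L+2N}(s)-o_\eta(1)\geq\Gamma_N^{L+2N}(s')-\frac\varepsilon2-o_\eta(1)\geq\Gamma_N^L(\sigma',\tau')-\frac\varepsilon2-o_\eta(1).
\]
This proves the proposition.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm3}}

Record a path of length at most $K_0N$ once every $\lfloor\delta N/2\rfloor$ steps. Repeating the last configuration if necessary, we obtain for large $N$ a sequence with $n=\lceil4K_0/\delta\rceil$ steps whose consecutive overlaps are at least $1-\delta$. So by Proposition \ref{prop:bounded}$(i)$, for fixed $K_0,\delta,\lambda$ and $\varepsilon'>0$, with high probability
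\begin{equation}\label{upper}
\Gamma_N^{K_0N}(\sigma,\tau)\leq V_q(\delta,\lambda)+\lambda\,\mathrm{def}(\sigma,\tau)+\varepsilon'\qquad\mbox{whenever }|R(\sigma,\tau)-q|\leq\delta.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Apply \eqref{upper} with $\lambda=1/\delta$ to a pair in $S_N(q,\delta)$, which exists by admissibility. By \eqref{lip}, $V_q(\delta,1/\delta)\geq-C$ for all $\delta$. Hence $\Gamma(q)$ is finite. Let $K_0$ be given by Theorem \ref{thm2} for the error $\varepsilon/4$.

For the upper bound, choose $\delta$ with $V_q(\delta,1/\delta)\leq\Gamma(q)+\varepsilon/4$, and let $\eta\leq\min(\delta,\varepsilon\delta/8)$. Pairs in $S_N(q,\eta)$ have deficit at most $2\eta$. By Theorem \ref{thm2} and \eqref{upper}, with high probability all of them satisfy
\[
\Gamma_N^{N^A}(\sigma,\tau)\leq\Gamma_N^{K_0N}(\sigma,\tau)+\frac\varepsilon4\leq V_q(\delta,1/\delta)+\frac{2\eta}\delta+\frac\varepsilon2\leq\Gamma(q)+\varepsilon.
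\]

For the lower bound, let $\eta_1$ be given by Proposition \ref{prop:alike} for the error $\varepsilon/2$, and let $\delta'>0$ be small. Apply Proposition \ref{prop:bounded}$(ii)$ with parameters $(\delta',1/\delta')$ and error $\delta'$. For some $n$, with high probability there is a sequence with $d(\sigma^{t-1},\sigma^t)\leq\delta'$, $|R(\sigma^0,\sigma^n)-q|\leq2\delta'$, and
\[
\frac{H_N^h(\sigma^t)}N\geq\Gamma(q)-\delta'+\frac{\mathrm{def}(\sigma^0,\sigma^n)}{\delta'}\qquad\mbox{for all }t.
\]
By \eqref{lip}, this forces $\mathrm{def}(\sigma^0,\sigma^n)\leq C\delta'$. With high probability we also have $\max H_N^{h_i}/N\leq M(h_i)+\delta'^2$ for $i=1,2$. It follows that $(\sigma^0,\sigma^n)\in S_N(q,\eta_1)$ if $\delta'$ is small, and that $H_N^h(\sigma^t)/N\geq\Gamma(q)-3\delta'$ for all $t$.

Join consecutive terms by shortest paths in the cube. This gives a path of length at most $nN\leq N^2$ and of level at least $\Gamma(q)-3\delta'-C\sqrt{\delta'}\geq\Gamma(q)-\varepsilon/4$. By Theorem \ref{thm2},
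\[
\Gamma_N^{K_0N}(\sigma^0,\sigma^n)\geq\Gamma(q)-\varepsilon/2.
\]
Proposition \ref{prop:alike} then gives $\Gamma_N^{(K_0+4)N}(\sigma,\tau)\geq\Gamma(q)-\varepsilon$ for all pairs in $S_N(q,\eta_1)$. Since $\Gamma_N^L$ is nondecreasing in $L$, the theorem follows with $K=K_0+4$, after decreasing $\eta$ so that $\eta\leq\eta_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
The upper bound follows from Theorem \ref{thm2} and \eqref{upper} with $\lambda=0$. For the lower bound, apply Proposition \ref{prop:bounded}$(ii)$ with $\lambda=0$ and error $\delta$. The resulting sequence has $|R(\sigma^0,\sigma^n)-q|\leq2\delta$. For large $N$, we can append a configuration within distance $2\delta$ of $\sigma^n$ whose overlap with $\sigma^0$ is exactly $q_N$. Joining consecutive terms by shortest paths gives, by \eqref{lip}, a path of length at most $(n+1)N\leq N^A$ and of level at least $V_q(\delta,0)-\delta-C\sqrt\delta$. Letting $\delta\downarrow0$ completes the proof.
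\end{proof}

\appendix
\setcounter{secnumdepth}{0}
\section{Appendix}

We record the standard estimate behind \eqref{lip}. As in Section \ref{sec3}, $\|G^{(p)}\|$ is the maximum of $\la G^{(p)},u_1\otimes\cdots\otimes u_p\ra$ over unit vectors.

\begin{lemma}\label{lem:norm}
For an absolute constant $C_0$, we have $\e\|G^{(p)}\|\leq C_0p\sqrt N$, and $\|G^{(p)}\|\leq2C_0p\sqrt N$ with high probability. Moreover,
\[
|H_N(x)-H_N(y)|\leq\mathcal L_N\sqrt N\,|x-y|\qquad\mbox{for }|x|,|y|\leq\sqrt N,
\]
where $\e\mathcal L_N\leq C$, and $\mathcal L_N\leq2C$ with high probability.
\end{lemma}

\begin{proof}
The unit sphere has a $1/(2p)$-net of size at most $(1+4p)^N$, and $\|G^{(p)}\|$ is at most twice the maximum over $p$-tuples from this net. So $\e\|G^{(p)}\|\leq2\sqrt{2pN\log(1+4p)}$. Changing one factor of $x^{\otimes p}$ at a time gives the Lipschitz bound with
\[
\mathcal L_N=N^{-1/2}\sum_pp|c_p|\,\|G^{(p)}\|,
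\]
and $\sum_pp^2|c_p|<\infty$. The statements in probability follow from Gaussian concentration.
\end{proof}

The last lemma supplies the refinements used in the proof of Theorem \ref{thm4}.

\begin{lemma}\label{lem:refine}
For every $r\geq1$ and $\kappa>0$ there is an integer $s$ with the following property. Suppose that $ks$ divides $N$, and let an equipartition into $k$ blocks and a subspace $V\subset\R^N$ of dimension at most $r$ be given. Then each block can be split into $s$ equal parts so that the averaging projection $E$ of the new partition satisfies
\[
|P_V(\sigma-E\sigma)|\leq\kappa\sqrt N\qquad\mbox{for all }\sigma\in\Sigma_N.
\]
\end{lemma}

\begin{proof}
Put $\alpha=\kappa/(6\sqrt r)$ and $T=(2\alpha^{-2}+1)^r$, and take $s\geq T/\alpha^2$. For each vector $v$ of an orthonormal basis of $V$, define $\hat v$ as follows. If $|\sqrt Nv_i|\leq1/\alpha$, round $\sqrt Nv_i$ toward zero to a multiple of $\alpha$ and call the result $\sqrt N\hat v_i$. Otherwise set $\hat v_i=0$. Then $\|v-\hat v\|_1\leq2\alpha\sqrt N$.

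The rounded basis vectors sort the sites into at most $T$ classes. Within each block, list the sites class by class, and cut the list into $s$ equal parts. At most $T$ of these parts meet more than one class, so such mixed parts contain at most $TN/s\leq\alpha^2N$ sites in total. Let $\tilde v$ equal zero on the mixed parts and $\hat v$ elsewhere. Then $E\tilde v=\tilde v$, and $\|v-\tilde v\|_1\leq3\alpha\sqrt N$ by the Cauchy--Schwarz inequality. Therefore
\[
|\la v,\sigma-E\sigma\ra|=|\la v-\tilde v,\sigma-E\sigma\ra|\leq6\alpha\sqrt N=\kappa\sqrt{N/r}.
\]
Summing the squares over the basis finishes the proof.
\end{proof}

\end{document}
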